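\documentclass[eqsecnum,prb]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sa}{\mathrm{sa}}

\begin{document}

\title{Modular covariance of tempered field theories\\ as a consequence of the split property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in three or more space-time dimensions, the split property forces every tempered pointlike field to have finitely many Lorentz components. Haag-Swieca compactness of a single local algebra is already sufficient. If the vacuum is cyclic for such fields, then the Bisognano-Wichmann property, the spin-statistics connection and the PCT theorem follow. This proves a conjecture of Guido and Longo for all theories with a cyclic family of tempered fields, without assumptions on their transformation law or particle content.
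\end{abstract}

\maketitle

\section{Introduction}

The vacuum modular group of a wedge algebra is expected to coincide with the Lorentz boosts that preserve the wedge. Bisognano and Wichmann proved this for Wightman fields.\cite{BW} Their result accounts for the Unruh effect, and it leads to wedge duality and to algebraic versions of the PCT and spin-statistics theorems.\cite{GL}

One of their hypotheses has no evident physical meaning: the fields must transform under finite-dimensional representations of the Lorentz group. It cannot simply be dropped. Streater\cite{Str} and Oksak and Todorov\cite{OT} constructed tempered local fields with infinitely many components which violate the spin-statistics connection and PCT symmetry. These examples have too many local degrees of freedom to satisfy the split property.\cite{DL} Guido and Longo therefore proposed that the split property should suffice to derive the geometric action of the modular group.\cite{GL,Gui}

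The positive results obtained since then rest on additional structure. For general nets, Borchers' theorem\cite{Bor} determines how the modular group acts on translations. The full Bisognano-Wichmann property is known for conformal theories,\cite{BGL} and for asymptotically complete theories of massive\cite{Mun} or massless\cite{DM} particles under restrictions on their multiplicities. There are also criteria in terms of the Poincar\'e representation or of the modular objects.\cite{Bor98,Mor,MNO} On the side of fields, the no-go theorem of Grodsky and Streater\cite{GS} relates infinitely many components to infinite degeneracy, but it concerns one-particle states. Closest to the present work is Bostelmann's analysis,\cite{Bos1,Bos2} which builds on that of Haag and Ojima.\cite{HO} It yields finite-dimensional spaces of fields from a microscopic phase space condition, which prescribes the accuracy of finite-rank approximations as the localization region shrinks. That condition does not follow from the split property. For example, free scalar fields with masses $1,2,3,\ldots$ form a split theory\cite{BuWi} with infinitely many independent fields of the same dimension.

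In this paper we prove that the split property, for a single pair of regions, excludes tempered fields with infinitely many components altogether. The conjecture of Guido and Longo follows whenever the vacuum is cyclic for the tempered fields of the theory. This covers the whole class of theories in which the classical counterexamples were found, with arbitrary interaction. The conjecture as originally stated does not refer to fields, and we make no claim about nets that lack a cyclic family of them.

The method is taken from Bostelmann's proof of operator product expansions.\cite{Bos2} A singular field is approximated by bounded local operators, its behavior is controlled by an edge-of-the-wedge argument with polynomial bounds, and the phase space condition is applied to the approximants. There, the growing norms of the approximants are offset by the high order of the phase space approximation. Mere compactness provides no such order. We replace it with a truncation argument, which uses the modular group to keep the approximants uniformly bounded.

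Section~\ref{setting} fixes the framework. In Sec.~\ref{main} we determine the Lorentz transformation law of pointlike vectors. Section~\ref{fields} applies the result to Wightman fields and derives the Bisognano-Wichmann property. The scope of the argument is discussed in Sec.~\ref{concl}.

\section{Local nets, compactness and pointlike vectors}\label{setting}

We work on Minkowski space $\R^{s+1}$ with $s\geq2$, and write $G$ for the universal covering of the connected Lorentz group. A theory is given by an isotonous net $\Oo\mapsto\A(\Oo)$ of von Neumann algebras on a Hilbert space $\Hh$, indexed by the open bounded regions. The net is covariant under a strongly continuous unitary representation $U$ of $\R^{s+1}\rtimes G$, which has an invariant unit vector $\Omega$. The translations $U(x)=\exp(iP_\mu x^\mu)$ obey the spectrum condition. We set $H=P_0$ and $A(x)=U(x)AU(x)^*$, and denote by $P_H(E)$ the spectral projection of $H$ for $[0,E]$. Scalar products are antilinear in the first entry.

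To include Fermi fields, we allow for a grading. This is a self-adjoint unitary $\Gamma$ which commutes with $U$, fixes $\Omega$ and normalizes each $\A(\Oo)$. Locality means that
\begin{equation}
\kappa\A(\Oo_1)\kappa^*\subset\A(\Oo_2)',\qquad \kappa:=\frac{1+i\Gamma}{1+i},
\end{equation}
for spacelike separated $\Oo_1,\Oo_2$. For a net of observables, $\Gamma=1$.

Let $W=\{x: x^1>|x^0|\}$, and let $\A(\pm W)$ be generated by the local algebras of regions in $\pm W$. We assume that $\Omega$ is cyclic for $\M:=\A(W)$. By covariance and locality it is then separating for $\M$ and for every $\A(\Oo)$. Let $\Delta,J$ be the modular objects of $(\M,\Omega)$, and let $a_t\in G$ be the boost of rapidity $t$ in the $x^1$ direction. We define
\begin{equation}
V(t):=\Delta^{-it/2\pi},\qquad Z(t):=U(a_t)V(-t).
\end{equation}
The \emph{Bisognano-Wichmann property} is the statement $Z(t)=1$. Borchers' theorem\cite{Bor} asserts that
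\begin{equation}\label{borchers}
V(t)U(x)V(t)^*=U(a_tx),\qquad JU(x)J=U(jx),
\end{equation}
where $j$ reverses the signs of $x^0$ and $x^1$. In particular, $J$ commutes with $P_0$ and $P_1$. Since $U(a_t)$ normalizes $\M$ and fixes $\Omega$, it commutes with $\Delta$. Hence, as is well known,\cite{Mun,Mor} $Z$ is a unitary one-parameter group which commutes with $V$ and with the translations, fixes $\Omega$, and normalizes $\M$ and $\M'$.

Our only phase space assumption is the following qualitative form of the Haag-Swieca criterion.\cite{HS}

\medskip\noindent
(C) \emph{There is a nonempty region $\Oo$ such that the set $\{P_H(E)A\Omega: A\in\A(\Oo),\ \|A\|\leq1\}$ is precompact for every $E>0$.}
\medskip

After a translation, we may take $\Oo\subset W$. Condition (C) is weaker than energy nuclearity.\cite{BuWi} It is also known to follow from the split property.\cite{BDL} We include a proof, to make clear that one pair of regions is enough.

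\begin{lemm}\label{split}
If $\A(\Oo)\subset\mathfrak{N}\subset\A(\hat\Oo)$ for some nonempty regions $\Oo\subset\hat\Oo$ and some type I factor $\mathfrak{N}$, then {\rm(C)} holds.
\end{lemm}

\begin{proof}
Let $(A_l)$ be a bounded sequence in $\A(\Oo)$. We look for a subsequence along which $e^{-H}A_l\Omega$ converges. After passing to a subsequence and subtracting a weak cluster point, we have $A_l\Omega\to0$ weakly. Then $A_l\to0$ weakly, because $\Omega$ is separating. The even and odd parts can be treated separately, so we assume the $A_l$ to be homogeneous.

For $x$ in some nonempty open set, $B_l:=\kappa A_l(x)\kappa^*$ lies in $\mathfrak{N}'$. Evaluating on product vectors of the tensor factorization defined by $\mathfrak{N}$, we see that $A_l^*B_l\to0$ weakly. Thus $F_l(x):=(A_l\Omega|U(x)A_l\Omega)\to0$ on this open set. The $F_l$ extend to uniformly bounded analytic functions on the forward tube. For $e$ in the open forward cone, the Poisson inequality for $\tau\mapsto\log|F_l(x+\tau e)|$ gives $F_l(x+ie)\to0$. By Vitali's theorem, $F_l\to0$ throughout the tube. In particular, $\|e^{-H}A_l\Omega\|\to0$.
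\end{proof}

It is convenient to describe a field by the generalized vector that it creates from the vacuum. For $k\in\{1,2,\ldots\}$, let $\Hh_{-k}$ be the completion of $\Hh$ in the norm $\|\xi\|_{-k}=\|(1+H)^{-k}\xi\|$. Both $U(g)$ and $V(t)$ transform $H$ into a combination of the $P_\mu$ which lies between two positive multiples of $H$. They therefore extend to strongly continuous representations on $\Hh_{-k}$ by bounded operators. The operators $U(x)$, $Z(t)$, $\Gamma$ and $J$ extend isometrically. For a test function $f$, the map
\begin{equation}
\xi\mapsto\xi(f):=\int f(x)\,U(x)\xi\,dx
\end{equation}
is bounded from $\Hh_{-k}$ to $\Hh$.

Let $\Oo_r$ be the double cone $|x^0|+|\mathbf{x}|<r$, and let the subscript ``sa'' denote self-adjoint elements. In analogy to the definition of point fields by Fredenhagen and Hertel,\cite{FH} we call the elements of
\begin{equation}\label{defL}
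\Ll_k:=\bigcap_{r>0}\overline{\A(\Oo_r)_{\sa}\Omega}\qquad(\text{closure in }\Hh_{-k})
\end{equation}
\emph{pointlike vectors}. This is a closed real subspace of $\Hh_{-k}$, invariant under $\Gamma$ and $U(G)$. By smearing the approximating operators, we find for $\xi\in\Ll_k$ and real $f$ with compact support in a region $\Oo$ that
\begin{equation}\label{smeared}
\xi(f)\in\overline{\A(\Oo)_{\sa}\Omega}\qquad(\text{closure in }\Hh).
\end{equation}
We write $\Ll_k^{\C}=\Ll_k+i\Ll_k$. Nothing is assumed about the dimension of $\Ll_k$, or about the action of $G$ on it.

\section{Lorentz transformations of pointlike vectors}\label{main}

We now show that (C) implies $Z(t)=1$ on $\Ll_k$. The idea is as follows. On a pointlike vector, the modular group acts with finitely many real exponents $n$. At large rapidity the highest one dominates, so that
\begin{equation}
e^{-nt}U(a_t)\xi\approx Z(t)\xi_n
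\end{equation}
for a fixed vector $\xi_n$. The left-hand side stays localized at the origin, while the right-hand side has constant norm and a constant energy distribution. Compactness should then force the motion under $Z$ to be almost periodic. Finally, nonzero frequencies of $Z$ turn out to be incompatible with the remaining Lorentz transformations.

These three steps are carried out in Secs.~\ref{orbit} to~\ref{freq}.

\subsection{The modular orbit}\label{orbit}

This step does not use (C). Let $\xi\in\Ll_k$ with $\Gamma\xi=\epsilon\xi$, where $\epsilon=\pm1$. We choose self-adjoint $A_r\in\A(\Oo_r)$ of the same parity such that $A_r\Omega\to\xi$ in $\Hh_{-k}$ as $r\to0$.

Fix $E>0$, and let $Q$ be the spectral projection of $P_0^2-P_1^2$ for $[0,E^2]$. By Eq.~\eqref{borchers}, $Q$ commutes with $\Delta$ and $J$. On its range we have $H\leq E+|P_1|$. Therefore
\begin{equation}
\eta_\pm:=Q(1\mp iP_1)^{-k}\xi
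\end{equation}
are proper vectors in $\Hh$. With $e_1$ the unit vector in the $x^1$ direction, the self-adjoint operators
\begin{equation}
B_r^\pm:=\frac{1}{(k-1)!}\int_0^\infty\rho^{k-1}e^{-\rho}\,A_r\big(\pm(r+\rho)e_1\big)\,d\rho
\end{equation}
belong to $\A(\pm W)$. They satisfy
\begin{equation}
QB_r^\pm\Omega=Q(1\mp iP_1)^{-k}U(\pm re_1)A_r\Omega\ \longrightarrow\ \eta_\pm\quad\text{in }\Hh.
\end{equation}
The vectors $B_r^+\Omega$ are fixed by $J\Delta^{1/2}$. The vectors $\kappa B_r^-\Omega$ are fixed by $J\Delta^{-1/2}$, since $\kappa B_r^-\kappa^*\in\M'$. Both operators are closed and commute with $Q$, and $\kappa$ equals $1$ on even and $-i$ on odd vectors. It follows that
\begin{equation}\label{tomita}
\Delta^{1/2}\eta_+=J\eta_+,\qquad\Delta^{-1/2}\eta_-=\epsilon J\eta_-.
\end{equation}
In particular, $V(t)\eta_\pm$ extends to a bounded continuous function on the strip $0\leq\pm\,\mathrm{Im}\,t\leq\pi$, analytic in its interior.

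Now let $\psi\in P_H(E)\Hh$, so that $Q\psi=\psi$, and consider $F(t):=(\psi|V(t)\xi)$ for real $t$. By Eq.~\eqref{borchers},
\begin{equation}\label{Frep}
F(t)=\big(\psi\,\big|\,(1\mp iP_1(t))^k\,V(t)\eta_\pm\big),\qquad P_1(t):=P_0\sinh t+P_1\cosh t.
\end{equation}
The operator $P_H(E)P_1(t)$ is entire in $t$, with norm at most $Ee^{|\mathrm{Re}\,t|}$. The two expressions in Eq.~\eqref{Frep} thus continue $F$ to the upper and to the lower strip. They agree on the real axis. By Painlev\'e's theorem, $F$ is analytic for $|\mathrm{Im}\,t|<\pi$, and it is continuous on the closed strip with
\begin{equation}\label{Fbound}
|F(t)|\leq c\,e^{k|\mathrm{Re}\,t|}.
\end{equation}

To compute the boundary values, we use $P_1(t\pm i\pi)=-P_1(t)$ and $J\eta_\pm=Q(1\pm iP_1)^{-k}J\xi$. Together with Eq.~\eqref{tomita}, this gives for real $t$
\begin{equation}
F(t+i\pi)=(\psi|V(t)J\xi),\qquad F(t-i\pi)=\epsilon\,(\psi|V(t)J\xi).
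\end{equation}
A second application of Painlev\'e's theorem extends $F$ to an entire function with $F(t+2\pi i)=\epsilon F(t)$. Hence $F(t)$, or $e^{t/2}F(t)$ in the odd case, is a Laurent series in $e^t$. The bound \eqref{Fbound} leaves only finitely many terms. Thus $F$ is a linear combination of the functions $e^{nt}$ with $|n|\leq k$, where $n$ is an integer for $\epsilon=1$ and half an odd integer for $\epsilon=-1$.

By interpolation, the coefficients of such a sum are linear combinations of its values at finitely many real points $t_l$, with weights that do not depend on $\psi$ or $E$. We define $\xi_n$ as the same combinations of the vectors $V(t_l)\xi$. Since vectors of bounded energy separate the points of $\Hh_{-k}$, we obtain $V(t)\xi=\sum_ne^{nt}\xi_n$. The uniqueness of this expansion implies $V(t)\xi_n=e^{nt}\xi_n$. Extending by linearity, we arrive at the first step.

\begin{prop}\label{expansion}
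Every $\xi\in\Ll_k^{\C}$ has a unique decomposition $\xi=\sum_n\xi_n$, with $n\in\frac12\mathbb{Z}$ and $|n|\leq k$, into vectors $\xi_n\in\Hh_{-k}$ such that $V(t)\xi_n=e^{nt}\xi_n$. The $\xi_n$ depend linearly and continuously on $\xi$. Only integer $n$ occur for even $\xi$, and only noninteger $n$ for odd $\xi$. Consequently,
\begin{equation}\label{boost}
U(a_t)\xi=\sum_ne^{nt}Z(t)\xi_n.
\end{equation}
\end{prop}

This is a modular counterpart of the finite Lorentz covariance of tempered two-point functions.\cite{BEG} Analytic continuation in rapidity has also been used in Refs.~\onlinecite{Mun} and~\onlinecite{Bor98}. Note that the $\xi_n$ are not yet known to be pointlike, since $V(t)$ need not preserve localization along the edge of $W$.

As $Z(t)$ is isometric, the extreme exponents in Eq.~\eqref{boost} determine the growth of $\|U(a_t)\xi\|_{-k}$ for $t\to\pm\infty$. For $\xi\in\Ll_k^\C$ and real $\lambda,\nu$, this yields the implication
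\begin{equation}\label{eigen}
U(a_t)\xi=e^{(\lambda+i\nu)t}\xi\ \ \text{for all }t\quad\Longrightarrow\quad V(t)\xi=e^{\lambda t}\xi,\quad Z(t)\xi=e^{i\nu t}\xi.
\end{equation}

\subsection{Almost periodicity}\label{almost}

From now on we assume (C) for a region $\Oo\subset W$. Suppose that $\zeta\in\Hh$ satisfies
\begin{equation}\label{near}
\mathrm{dist}\big(Z(t)\zeta,\ \A(\Oo)_{\sa}\Omega\big)\to0\qquad(t\to\infty).
\end{equation}
We claim that the orbit $\{Z(t)\zeta:t\geq0\}$ is precompact. Condition (C) does not apply directly, because Eq.~\eqref{near} gives no control over the norms of the approximating operators. We therefore truncate them.

Given $\delta>0$, we choose $B'\in\M'$ and $E,K>0$ such that
\begin{equation}
\|\zeta-B'\Omega\|\leq\delta,\qquad\|(1-P_H(E))\zeta\|\leq\delta,\qquad\|B'\|\,(\|\zeta\|+\delta)\leq K\delta.
\end{equation}
For each sufficiently large $t$, there is $A\in\A(\Oo)_\sa$ with $\|A\Omega-Z(t)\zeta\|\leq\delta$. Let $T$ be the spectral projection of $A$ for the complement of $[-K,K]$. Then $K\|T\Omega\|\leq\|A\Omega\|\leq\|\zeta\|+\delta$. The operator $Z(t)B'Z(t)^*$ belongs to $\M'$, and so commutes with $T$. This gives an estimate which is uniform in $t$:
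\begin{equation}
\|TZ(t)\zeta\|\leq\delta+\|T\,Z(t)B'Z(t)^*\Omega\|\leq\delta+\|B'\|\,\|T\Omega\|\leq2\delta.
\end{equation}
Hence $\|Z(t)\zeta-(1-T)A\Omega\|\leq3\delta$. Since $Z(t)$ commutes with $H$, we conclude that
\begin{equation}
\|Z(t)\zeta-P_H(E)(1-T)A\Omega\|\leq4\delta,\qquad\|(1-T)A\|\leq K.
\end{equation}
By (C), the orbit therefore lies within $4\delta$ of a precompact set for all large $t$. The initial part of the orbit is compact by continuity. As $\delta$ was arbitrary, the claim follows.

It follows further that $\zeta$ lies in the pure point subspace of $Z$. Indeed, its continuous part $\zeta_c$ also has a precompact orbit, which is uniformly approximated by its image under a finite-rank projection $p$. The time average of $\|pZ(t)\zeta_c\|^2$ vanishes by Wiener's theorem, so $\zeta_c=0$.

We apply this to a nonzero $\xi\in\Ll_k$. Let $n$ be the largest exponent with $\xi_n\neq0$. By Eq.~\eqref{boost},
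\begin{equation}\label{top}
\big\|e^{-nt}U(a_t)\xi-Z(t)\xi_n\big\|_{-k}\to0\qquad(t\to\infty).
\end{equation}
The vectors $e^{-nt}U(a_t)\xi$ belong to $\Ll_k$. In view of Eq.~\eqref{smeared}, $\zeta=\xi_n(f)$ satisfies Eq.~\eqref{near} for every real $f$ with compact support in $\Oo$. The part of $\xi_n$ in the continuous subspace of $Z$ on $\Hh_{-k}$ thus vanishes after smearing with any such $f$. Letting $f$ tend to a point measure, we see that this part is zero.

Vectors in the pure point subspace are recurrent, so there is a sequence $t_l\to\infty$ with $Z(t_l)\xi_n\to\xi_n$. Equation~\eqref{top} now shows that
\begin{equation}
\xi_n=\lim_{l\to\infty}e^{-nt_l}U(a_{t_l})\xi\ \in\ \Ll_k.
\end{equation}
We can then repeat the argument with $\xi-\xi_n\in\Ll_k$. After finitely many steps, all components of $\xi$ are seen to be pointlike and to lie in the pure point subspace. Moreover, $Z(t)\xi_n=e^{-nt}U(a_t)\xi_n$ is pointlike, so $Z(t)$ preserves $\Ll_k$.

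Let $\Pi_\nu$ be the projection onto the eigenspace $Z(t)=e^{i\nu t}$ in $\Hh_{-k}$. By the mean ergodic theorem, the time averages of $\cos(\nu t)Z(t)\xi$ and $\sin(\nu t)Z(t)\xi$ converge separately. For $\xi\in\Ll_k$ their limits lie in $\Ll_k$, whence $\Pi_\nu\xi\in\Ll_k^\C$. This completes the second step.

\begin{prop}\label{purepoint}
Assume {\rm(C)}. For every $\xi\in\Ll_k^\C$, the vectors $\xi_n$ and $\Pi_\nu\xi_n$ belong to $\Ll_k^\C$, and $\xi_n=\sum_\nu\Pi_\nu\xi_n$.
\end{prop}

\subsection{Exclusion of nonzero frequencies}\label{freq}

Here we use that $s\geq2$. The Lorentz transformations of the variables $x^0,x^1,x^2$ have the Lie algebra $\mathfrak{sl}(2,\R)$. We identify $a_t$ with the lift of $\mathrm{diag}(e^{t/2},e^{-t/2})$, and denote by $b_y,\bar b_y\in G$ the lifts of the upper and lower unipotent one-parameter subgroups. With $\sigma:=b_{-1}\bar b_1b_{-1}$, one has
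\begin{equation}\label{group}
a_tb_ya_{-t}=b_{e^ty},\qquad\sigma a_t\sigma^{-1}=a_{-t},\qquad\bar b_{e^{-t}}=b_{e^t}\,\sigma\,a_{-2t}\,b_{e^t}.
\end{equation}
The last relation follows by conjugating $\bar b_1=b_1\sigma b_1$ with $a_t$.

Suppose that $Z$ acts nontrivially on $\Ll_k$. By Proposition~\ref{purepoint}, there is a nonzero $w\in\Ll_k^\C$ with
\begin{equation}
V(t)w=e^{nt}w,\qquad Z(t)w=e^{i\nu t}w,\qquad\nu\neq0.
\end{equation}
Among all such vectors, we choose one for which $n$ is maximal. Using Proposition~\ref{purepoint} again, we see that $\chi_m$ is then invariant under $Z$ for every $\chi\in\Ll_k^\C$ and every $m>n$.

We first show that $w$ is fixed by the $b_y$. Put $\chi=U(b_1)w$. For $y=e^t$, Eqs.~\eqref{boost} and~\eqref{group} give
\begin{equation}
U(b_y)w=\sum_my^{m-n-i\nu}\,Z(t)\chi_m.
\end{equation}
The left-hand side tends to $w$ as $y\to0$. This requires $\chi_m=0$ for $m<n$, and $y^{-i\nu}Z(t)\chi_n\to w$. Since $y^{-i\nu}Z(t)$ is an isometry that fixes $w$, the latter means $\chi_n=w$. We are left with
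\begin{equation}\label{null}
U(b_y)w-w=\sum_{m>n}y^{m-n-i\nu}\,\chi_m\qquad(y>0).
\end{equation}
Thus the vectors $U(b_y)w$, $y\geq0$, span a finite-dimensional space. It is invariant under the semigroup $U(b_y)$, $y\geq0$, which therefore acts on it by a matrix exponential. If the left-hand side of Eq.~\eqref{null} did not vanish identically, it would have the form $y^l(u+o(1))$ as $y\to0$, with an integer $l$ and $u\neq0$. Comparing with the lowest nonzero term on the right-hand side, we would get $y^{-i\nu}\chi_m\to u$. This is impossible for $\nu\neq0$. Hence $U(b_y)w=w$ for all $y\geq0$, and so for all real $y$.

Next consider $w':=U(\sigma)w\in\Ll_k^\C$. It satisfies $U(a_t)w'=e^{-(n+i\nu)t}w'$, and Eq.~\eqref{eigen} yields $Z(t)w'=e^{-i\nu t}w'$. For $\xi\in\Hh_{-k}$, let $\Tt(\xi)\subset\Hh$ be the closed span of all vectors $\xi(f)$. We have $U(g)\Tt(\xi)=\Tt(U(g)\xi)$ for $g\in G$. Because $Z(t)$ commutes with the translations, it acts as $e^{i\nu t}$ on $\Tt(w)$ and as $e^{-i\nu t}$ on $\Tt(w')$. Therefore
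\begin{equation}
\Tt(w)\perp U(\sigma)\Tt(w).
\end{equation}
But $\Tt(w)$ is invariant under all $U(a_t)$ and $U(b_y)$. The last relation in Eq.~\eqref{group} then shows that $\Tt(w)\perp U(\bar b_y)\Tt(w)$ for every $y>0$. In the limit $y\to0$ we obtain $\Tt(w)=\{0\}$, that is, $w=0$. This contradiction proves that $Z(t)=1$ on $\Ll_k$.

It remains to read off the action of $G$. Equation~\eqref{boost} has become $U(a_t)\xi=\sum_ne^{nt}\xi_n$. Thus the boosts act on the real Hilbert space $\Ll_k$ with a bounded generator $X$, which satisfies
\begin{equation}\label{algebraic}
\prod_{n\in\frac12\mathbb{Z},\ |n|\leq k}(X-n)=0.
\end{equation}
The same holds for every conjugate of the boost subgroup, since $\Ll_k$ is invariant under $G$. The Lie algebra of $G$ is simple, so it has a basis consisting of generators of such conjugates. Coordinates of the second kind with respect to this basis show that the representation on $\Ll_k$ is norm continuous. By Eq.~\eqref{algebraic} and the Poincar\'e-Birkhoff-Witt theorem, its generators generate a finite-dimensional unital algebra. As $G$ is connected, this algebra contains all $U(g)|_{\Ll_k}$.

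Finally, in a finite-dimensional representation of $\mathfrak{sl}(2,\R)$, the rotation by $2\pi$ acts as $(-1)^{2n}$ on vectors of boost weight $n$. By Proposition~\ref{expansion}, this sign agrees with the grading. We have thus proved our main result on pointlike vectors.

\begin{thm}\label{vectors}
Assume {\rm(C)}, and let $\xi\in\Ll_k$. Then $Z(t)\xi=\xi$ for all $t$. The vectors $U(g)\xi$, $g\in G$, span a finite-dimensional space, on which all boost weights have modulus at most $k$. The rotation by $2\pi$ maps $\xi$ to $\Gamma\xi$.
\end{thm}

\section{Wightman fields and the Bisognano-Wichmann property}\label{fields}

We now pass from vectors to operators. By a \emph{family of tempered fields} of the net we mean a real vector space $\Phi$ of Hermitian operator-valued tempered distributions with the following properties.
\begin{enumerate}
\item[(i)] The fields are defined on a common dense domain $\mathcal{D}\ni\Omega$, which is invariant under the smeared fields, under $U$ and under $\Gamma$.
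\item[(ii)] They are translation covariant. The space $\Phi$ is spanned by even and odd fields, which obey normal commutation relations.
\item[(iii)] For real $f$ with compact support in $\Oo$, the operator $\phi(f)$ has a closed symmetric extension affiliated with $\A(\Oo)$.
\item[(iv)] With $\phi$, also $\phi^g(x):=U(g)\phi(g^{-1}x)U(g)^*$ belongs to $\Phi$, for every $g\in G$.
\end{enumerate}
These are the Wightman axioms, together with the usual link to a net,\cite{DSW} but without a finite-dimensional transformation law. No energy bounds are required. For a net of observables, the Hermitian fields of Fredenhagen and Hertel\cite{FH} form such a family. We call $\phi$ a \emph{finite-component} field if the $\phi^g$ span a finite-dimensional space. The closed subspace generated from $\Omega$ by polynomials in the smeared fields is denoted by $\Hh_\Phi$.

\begin{lemm}\label{tovector}
For each $\phi\in\Phi$ there are $k$ and $\xi_\phi\in\Ll_k$ such that $\phi(f)\Omega=\xi_\phi(f)$. The map $\phi\mapsto\xi_\phi$ is linear and injective, and $\xi_{\phi^g}=U(g)\xi_\phi$.
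\end{lemm}

\begin{proof}
By translation covariance and the Bochner-Schwartz theorem, there is a tempered positive measure $\mu$ on the closed forward cone such that
\begin{equation}
\|\phi(f)\Omega\|_{-k}^2=\int(1+p_0)^{-2k}\,|\tilde f(p)|^2\,d\mu(p),\qquad\tilde f(p):=\int f(x)e^{ip\cdot x}dx.
\end{equation}
Let $f_r\geq0$ be test functions of integral one, supported in $\Oo_r$. For large $k$, dominated convergence shows that $\phi(f_r)\Omega$ has a limit $\xi_\phi$ in $\Hh_{-k}$. It satisfies $\xi_\phi(f)=\lim\phi(f*f_r)\Omega=\phi(f)\Omega$.

Let $B$ be an extension of $\phi(f_r)$ as in (iii), and let $T_l$ be the spectral projection of $|B|$ for $[0,l]$. Then $BT_l\in\A(\Oo_r)$. Both $BT_l\Omega$ and $(BT_l)^*\Omega=T_lB\Omega$ converge to $B\Omega$. Hence $\phi(f_r)\Omega$ lies in the closure of $\A(\Oo_r)_\sa\Omega$, and so $\xi_\phi\in\Ll_k$.

If $\xi_\phi=0$, then for every real $f$ with compact support in $\Oo$, the extension $B$ of $\phi(f)$ vanishes on the dense set $\A(\Oo)'\Omega$. Being symmetric, it is zero, so $\phi=0$. Linearity and covariance follow from $\phi(f)\Omega=\xi_\phi(f)$.
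\end{proof}

\begin{lemm}\label{products}
Let $Y$ be a unitary which fixes $\Omega$, commutes with the translations and normalizes $\M$. If $Y\xi_\phi=\xi_\phi$ for all $\phi\in\Phi$, then $Y=1$ on $\Hh_\Phi$.
\end{lemm}

\begin{proof}
Let $\psi\in\mathcal{D}$ with $Y\psi=\psi$, and let $f$ be real with compact support. It suffices to show that $Y\phi(f)\psi=\phi(f)\psi$, since the claim then follows by induction on the number of fields. After translating $f$ and $\psi$, we may assume that $f$ is supported in $W$. By (iii), we have for all $B'\in\M'$
\begin{equation}
(B'\Omega\,|\,\phi(f)\psi)=(B'\phi(f)\Omega\,|\,\psi).
\end{equation}
We replace $B'$ with $Y^*B'Y\in\M'$. The right-hand side does not change, because $\phi(f)\Omega$ and $\psi$ are fixed by $Y$. The left-hand side becomes $(B'\Omega|Y\phi(f)\psi)$. Since $\M'\Omega$ is dense, this proves the assertion.
\end{proof}

We can now state the consequences for field theories.

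\begin{thm}\label{BWthm}
Let the net $\A$ of Sec.~\ref{setting} satisfy the split property for one pair of regions, or more generally condition {\rm(C)}. Let $\Phi$ be a family of tempered fields of $\A$. Then every $\phi\in\Phi$ is a finite-component field. If $\Hh_\Phi=\Hh$, the following hold in addition.
\begin{enumerate}
\item[(a)] $\Delta^{it}=U(a_{-2\pi t})$. In particular, $\Delta^{it}\A(\Oo)\Delta^{-it}=\A(a_{-2\pi t}\Oo)$ for every region $\Oo$.
\item[(b)] Wedge duality holds: $\A(W)'=\kappa\A(-W)\kappa^*$.
\item[(c)] The rotation by $2\pi$ is represented by $\Gamma$. Thus Bose fields have integer and Fermi fields half-integer spin.
\item[(d)] For $s=3$, the fields admit a PCT operator.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{split}, we may assume (C). The first statement follows from Theorem~\ref{vectors} and Lemma~\ref{tovector}. For (a), we apply Lemma~\ref{products} to $Y=Z(t)$. For (c), we apply it to the product of $\Gamma$ and the rotation by $2\pi$. In both cases the hypothesis is supplied by Theorem~\ref{vectors}.

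By (a), the subalgebra $\kappa\A(-W)\kappa^*$ of $\M'$ is invariant under the modular group. It has $\Omega$ as a cyclic vector, so it equals $\M'$ by Takesaki's theorem.\cite{Tak} This proves (b).

Finally, $\Phi$ is now spanned by finite-component multiplets of Wightman fields, with normal commutation relations and a cyclic vacuum. For such fields, (d) is Jost's PCT theorem.\cite{SW}
\end{proof}

By covariance, (a) and (b) carry over to all wedges. If $\Omega$ is not cyclic for the fields, the proof still gives (a) and (c) as operator identities on $\Hh_\Phi$.

Our arguments also yield a converse to the theorem of Bisognano and Wichmann, which needs no phase space assumption.

\begin{prop}
Let $\Phi$ be a family of tempered fields with $\Hh_\Phi=\Hh$. The Bisognano-Wichmann property holds if and only if every $\phi\in\Phi$ is a finite-component field.
\end{prop}

\begin{proof}
If $Z(t)=1$, then Proposition~\ref{expansion} gives Eq.~\eqref{algebraic}, and the finiteness of the Lorentz orbits follows as before. Conversely, in a finite-dimensional representation of $G$ the boost generator is diagonalizable with real eigenvalues. Equation~\eqref{eigen} then shows $Z(t)\xi_\phi=\xi_\phi$, and Lemma~\ref{products} applies.
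\end{proof}

\section{Conclusions and outlook}\label{concl}

We have shown that the finite transformation law in the Wightman axioms follows from phase space compactness. A single tempered field with infinitely many components makes the low-energy excitations of every local algebra noncompact. The failure of the split property in the examples of Refs.~\onlinecite{Str} and~\onlinecite{OT} is therefore a general fact, independent of their free dynamics. In split theories with a cyclic family of tempered fields, modular covariance, PCT symmetry and the spin-statistics connection all hold.

The restriction to $s\geq2$ is necessary. In $1+1$ dimensions, the boosts of a massive charged free field can be multiplied by a one-parameter group of gauge transformations. This leaves the net and its split property unchanged, but produces exactly the nonzero frequencies that were excluded in Sec.~\ref{freq}.

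Pointlike localization, on the other hand, can be relaxed somewhat. Let $S$ be a compact subset of the subspace $x^0=x^1=x^2=0$; in physical space-time, this may be a straight spacelike segment. If we replace $\Oo_r$ with $S+\Oo_r$ in Eq.~\eqref{defL}, the resulting space is still invariant under $a_t$, $b_y$ and $\sigma$. No other Lorentz transformations entered the proof of $Z(t)\xi=\xi$. That conclusion thus also holds for tempered excitations localized on $S$, provided that (C) is valid for a region containing $S$. It would be interesting to treat curved Wilson lines in a similar way.

Temperedness was essential, since it makes the sum in Eq.~\eqref{boost} finite and so provides a highest exponent. For fields with faster than polynomial growth in energy, this starting point of the induction is lost, and the present method gives no information.

\end{document}
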